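# FINDING A DRUM AND ITS POTENTIAL FROM THE NODAL LINES IN A SMALL WINDOW

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study the inverse nodal problem for $-\Delta+q$ when the nodal lines can be seen only inside one small disc. For polygons with rational angles, rectangles included, we prove that these data determine the polygon and any continuous potential of compact support. For closed surfaces of negative curvature they determine the surface, its metric and, up to a constant, the potential. If the surface is known, any infinite sequence of eigenfunctions is enough. The main step shows that nodal lines fix an eigenfunction in the disc, and its eigenvalue, with a rapidly decreasing error. A formula then gives the integrals of $q$ along the rays that leave the disc and return.

## Introduction

This paper concerns the eigenvalue problem for $-\Delta+q$ on a two-dimensional drum. The drum is covered except for a small disc, the window, through which we see the nodal lines of its eigenfunctions. No eigenvalues or amplitudes are measured. We show that for rational polygons and negatively curved surfaces these data determine the hidden part of the drum and the potential on it.

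Inverse nodal problems began with McLaughlin [19] and Hald and McLaughlin [10], who found a Sturm–Liouville potential from a dense set of nodes. In [20], [11] they treated smooth potentials on rectangles with a Diophantine ratio of sides. Densities on rectangles and potentials in three dimensions followed [15], [13]. In these multidimensional results the domain is known, and the nodal sets are observed throughout it. In one dimension the nodes in part of the interval can determine the whole potential [22], but an arbitrary subinterval will not do.

The closest results that pass from local data to a global conclusion in higher dimensions use richer data. The boundary control method [1] recovers a manifold from its eigenvalues and local values of its normalized eigenfunctions. Feizmohammadi and Krupchyk [7] do without the normalization. They recover a potential on a known manifold from the eigenvalues and the eigenfunctions on an open set, which must contain a point together with the points farthest from it.

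We meet two difficulties. First, the formula in [20] uses approximate nodal domains, which are located by perturbation theory. Our drums have no such perturbation theory, and we do not know that the window contains even one nodal domain. Second, the hidden potential shifts the phase of a returning wave only by an amount of order $\lambda^{-1/2}$. The eigenfunction must therefore be recovered from its nodal lines with an error smaller than this.

We overcome both by studying the Wronskian $u\nabla v-v\nabla u$ of two solutions with the same nodal lines. Picone's inequality shows that it is much smaller than either of its terms. In two dimensions it also controls $u(x)v(y)-v(x)u(y)$ wherever waves cross. Together these facts give an estimate that improves itself, and $v$ turns out to be a multiple of $u$ to infinite order.

We then turn to the inverse problem. The eigenfunctions in the window tell us when and where each ray returns, and this gives the shape. Their phases give the integrals of $q$ along the returning rays, and this gives the potential.

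Several ideas are borrowed. Ratios of solutions with a common zero set were studied by Logunov and Malinnikova [16]. Our Wronskian estimate uses the fact that a chord is determined by its midpoint, as does Zygmund's $L^4$ inequality [25]. Lemma 4 adapts a theorem of Marklof and Rudnick [17]. Recovering a shape from its rays is a form of lens or billiard rigidity, for which see [8], [2]; we prove the versions we need. Our method is two-dimensional, and we make no claim about higher dimensions.

## Main results

We consider the problem
$$-\Delta u+qu=\lambda u\quad\text{in } R\tag{1}$$
for two kinds of drums $(R,q)$.

(P) $R$ is a simple plane polygon whose angles are rational multiples of $\pi$, $q$ is continuous on $\bar R$, and $u=0$ on $\partial R$.

(N) $R$ is a closed, connected, oriented surface with a smooth metric of negative curvature, and $q$ is smooth.

Potentials and eigenfunctions are real. Let $u_1,u_2,\dots$ be any orthonormal basis of eigenfunctions, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$. For a second drum $(\tilde R,\tilde q)$ we write $v_j$ and $\tilde\lambda_j$. A *window* is an open geodesic disc $U$, of any radius, that is contained in both drums and on which their metrics agree. The billiard or geodesic flow is $\Phi_t$, and a *ray* is a trajectory that avoids the vertices.

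Put $h=\lambda_j^{-1/2}$. A sequence $u_j$ has *semiclassical measure* $\mu$ in $U$ if $\langle \mathrm{Op}_h(a)u_j,u_j\rangle\to\int a\,d\mu$ for all $a\in C_c^\infty(T^*U)$. The measure is carried by the unit covectors; see [24].

**Definition.** A sequence *crosses* in $U$ if it has a semiclassical measure whose support contains two linearly independent covectors above every point of $U$.

Our result for the forward problem is local.

**Theorem 1.** *Let $U$ be any connected smooth Riemannian surface, and let $q,\tilde q$ be bounded and continuous on $U$. Let $u_j,v_j$ be real solutions of*
$$(-\Delta+q)u_j=\lambda_ju_j,\qquad(-\Delta+\tilde q)v_j=\tilde\lambda_jv_j,$$
*bounded in $L^2(U)$, with $\lambda_j\to\infty$. Suppose that $u_j$ crosses in $U$, that $\liminf\|v_j\|_{L^2(K)}>0$ for some compact $K\subset U$, and that $u_j$ and $v_j$ have the same zero set for each $j$. Then*

a) *$\tilde q-q$ is a constant $\kappa$ in $U$;*

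b) *there are real numbers $c_j$, with $C^{-1}\le|c_j|\le C$ for large $j$, such that for every $V\Subset U$ and every $N$*
$$|\tilde\lambda_j-\lambda_j-\kappa|+\|v_j-c_ju_j\|_{L^2(V)}=O(\lambda_j^{-N}).\tag{2}$$

*Remark.* Crossing cannot be omitted. On a square with $q=q(y)$, the eigenfunctions $\sin(nx)f(y)$, with $f$ the one-dimensional ground state, have nodal lines that do not depend on $q$.

The formula is the following. In it $\Delta$ is the Laplacian of $R$, with Dirichlet conditions in case (P).

**Theorem 2.** *Let a sequence of eigenfunctions of a drum have semiclassical measure $\mu$ in $U$. Let $\rho\in\operatorname{supp}\mu$ start a ray which is in $U$ at time $t>0$. Let $a\ge0$ be a smooth symbol supported sufficiently near $\rho$, with $a(\rho)>0$, and let $A$ be a self-adjoint quantization of $a$ in $U$. Then*
$$\lim_{j\to\infty}\frac{2\operatorname{Im}\big(e^{it/2h}\langle e^{ith\Delta/2}Au_j,u_j\rangle\big)}{h\,\langle Au_j,u_j\rangle}=\frac1{\int a\,d\mu}\int a\,\Big(\int_0^tq\circ\Phi_s\,ds\Big)d\mu.\tag{3}$$
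*Up to $O(h^\infty)$, the quotient on the left depends only on $\lambda_j$ and on the restriction of $u_j$ to a compact subset of $U$.*

As $a$ shrinks to $\rho$, the right side of (3) tends to the integral of $q$ along the ray. For a crossing sequence, Theorem 1 says that the nodal lines in $U$ determine the left side once the additive constant in $q$ is fixed.

Our principal result is the uniqueness theorem.

**Theorem 3.** *Let two drums of the same kind have a common window $U$. Suppose that $u_j$ and $v_j$ have the same nodal lines in $U$ for all $j$ in a set of density one.*

a) *In case (P), $R=\tilde R$. If $q-\tilde q$ is constant near $\partial R$, then it is constant on $R$. In particular, $q=\tilde q$ if both have compact support.*

b) *In case (N), the identity map of $U$ extends to an isometry from $R$ onto $\tilde R$, under which $q-\tilde q$ is constant.*

If the surface is known, far fewer eigenfunctions are needed.

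**Theorem 4.** *Let $R$ be as in (N), and let $q,\tilde q$ be smooth. Suppose that some sequence of eigenfunctions for $q$ and some sequence for $\tilde q$, both with eigenvalues tending to infinity, have the same nodal lines in a window. Then $q-\tilde q$ is constant on $R$.*

*Remark.* On a rectangle, Theorem 3 removes the Diophantine condition of [20], its smoothness requirement, the need to know the rectangle, and the need to see more than a small disc. In exchange it uses a set of eigenfunctions of density one, where [20] can use any sequence of good ones.

*Remark.* The condition near $\partial R$ cannot be dropped. On $[0,\ell]\times[0,\pi]$ let $q(x)$ vanish near $x=0$ and $x=\ell$ without being symmetric, and put $\tilde q(x)=q(\ell-x)$. The separated eigenfunctions have the same eigenvalues and are proportional near $x=0$. The same example shows that Theorem 3 fails on an interval, even for compactly supported potentials.

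## The forward problem

We prove Theorem 1. We drop the index from $u$, $v$ and $\lambda$. Throughout, $j$ is large and constants do not depend on it. The sets $V'\Subset V\Subset U$ are open and connected, and $\|\cdot\|_V$ is the norm of $L^2(V)$. By elliptic regularity $u$ and $v$ are $C^1$. Put
$$W_j=\tilde\lambda_j-\lambda_j+q-\tilde q,\qquad J=u\nabla v-v\nabla u.$$
For any real $c$, the function $w=v-cu$ vanishes on the nodal lines of $u$, and
$$J=u\nabla w-w\nabla u,\qquad(-\Delta+q-\lambda)w=W_jv,\qquad\operatorname{div}J=-W_juv.$$
Since $J=0$ where $u=0$, we set $J/u=0$ there.

**Lemma 1.** *The functions $W_j$ are uniformly bounded, and for every $c$*
$$\|J/u\|_{V'}^2\le C\big(\|w\|_V^2+\|w\|_V\|W_jv\|_V\big).\tag{4}$$

*Proof.* Let $\varphi$ be Lipschitz, compactly supported, and zero where $u=0$. Then $\varphi_\varepsilon=\operatorname{sgn}\varphi\,(|\varphi|-\varepsilon)_+$ has compact support in $\{u\neq0\}$. Multiply the equation for $u$ by $\varphi_\varepsilon^2/u$, integrate, and let $\varepsilon\to0$. Fatou's lemma gives Picone's inequality
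$$\int_{u\ne0}\Big|\nabla\varphi-\varphi\frac{\nabla u}u\Big|^2\le\int|\nabla\varphi|^2+(q-\lambda)\varphi^2.$$
For $\varphi=\eta w$, with $\eta$ a smooth cutoff, it reads
$$\int_{u\ne0}\Big|\eta\frac Ju+w\nabla\eta\Big|^2\le\int|\nabla\eta|^2w^2+\int\eta^2W_jvw.\tag{5}$$
This gives (4). Now take $c=0$ and $\eta=1$ on $K$. The right side of (5) is nonnegative and $\int\eta^2v^2$ is bounded below, so $\tilde\lambda_j-\lambda_j\ge-C$. Exchanging $u$ and $v$ gives the opposite bound. ∎

The next lemma is the two-dimensional part of the argument. Write
$$[f,g]=h(f\nabla g-g\nabla f),\qquad\|f\|_*=\|f\|_V+\|(\Delta+h^{-2})f\|_V.$$
The letters $A,B,Q$ denote compactly microlocalized semiclassical pseudodifferential operators.

**Lemma 2.** *Let $\xi^1,\xi^2$ be linearly independent unit covectors at $x_0\in V$. There are $A_i$, elliptic at $(x_0,\xi^i)$, such that for all $f,g\in H^2(V)$*
$$\|A_1f\otimes A_2g-A_1g\otimes A_2f\|_{V\times V}\le C\|[f,g]\|_V+Ch^{1/2}\|f\|_*\|g\|_*.\tag{6}$$
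*Moreover,*
$$\|f\|_{L^\infty(V')}\le Ch^{-1/2}\|f\|_*.\tag{7}$$

*Proof.* Normalize $\|f\|_*=\|g\|_*=1$. Take isothermal coordinates with $x_0=0$ and metric $\varrho(x)|dx|^2$, where $\varrho(0)=1$. Rotate them so that $\xi^i=\xi(\tau_i)$, where $\xi(\tau)=(\sqrt{1-\tau^2},\tau)$ and $|\tau_i|<1$. In this proof $\Delta$ and $\nabla$ are Euclidean. With $L=-h^2\Delta-\varrho$, both $Lf$ and $Lg$ are $O(h^2)$ in $L^2$.

*Step 1: representation by plane waves.* Fix a compact interval $I\subset(-1,1)$ with $\tau_1,\tau_2$ in its interior, and fix $\chi\in C_c^\infty(-1,1)$ equal to 1 near $I$. For $x$ near 0 solve
$$|\nabla\phi|^2=\varrho,\qquad\partial_1\phi>0,\qquad2\nabla\phi\cdot\nabla a+a\Delta\phi=0,$$
with $\phi=x_2\tau$ and $a=\chi(\tau)$ on $x_1=0$. Put
$$EF(x)=(2\pi h)^{-1/2}\int e^{i\phi(x,\tau)/h}a(x,\tau)F(\tau)\,d\tau.$$
Near 0 the operator $E$ is bounded on $L^2$, and $LE=O(h^2)$. The Cauchy–Schwarz inequality gives $\|EF\|_\infty\le Ch^{-1/2}\|F\|$.

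We claim that there is an $F$, with $\|F\|\le C$, such that
$$B(f-EF)=O(h)\quad\text{in }L^2\tag{8}$$
for every $B$ microsupported in a fixed neighborhood $\mathcal N$ of the arc $\{0\}\times\xi(I)$.

This is the usual parametrix construction [24, Chapter 10]. Near the arc,
$$L=(hD_1+\Lambda)(hD_1-\Lambda)+O(h^\infty),$$
where $\Lambda$ is pseudodifferential in $x_2$, depends on $x_1$, and has principal symbol $(\varrho-\xi_2^2)^{1/2}$. The first factor is elliptic. Let $f^+$ be $f$ cut off microlocally to a neighborhood of the arc. Then $(hD_1-\Lambda)f^+=O(h)$, so the energy estimate bounds the trace of $f^+$ on $x_1=0$ in $L^2$. Let $F$ be the semiclassical Fourier transform of this trace. Microlocally for $(x,\xi_2)$ near $\{0\}\times I$, the difference $f^+-EF$ has zero trace and satisfies $(hD_1-\Lambda)(f^+-EF)=O(h^2)$. Duhamel's formula and Egorov's theorem give (8). Let $G$ correspond to $g$ in the same way.

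Off the unit covectors, $f$ is $O(h^2)$ in the semiclassical Sobolev space $H^2_h$, by ellipticity. Also $\|\cdot\|_\infty\le Ch^{-1}\|\cdot\|_{H_h^2}$. Covering the unit circle by finitely many arcs and using (8) on each, we obtain (7).

*Step 2: the Wronskian near one frequency.* Let $\zeta=\xi^1+\xi^2$. A chord which is not a diameter is determined by its midpoint. Hence, if two vectors close to the unit circle have a sum close to $\zeta$, then one is close to $\xi^1$ and the other to $\xi^2$.

Choose the following cutoffs:

- $\alpha$, equal to 1 near the unit circle and supported close to it;
- $\alpha_i$, equal to $\alpha$ near $\xi^i$ and with small support;
- $\omega$, equal to 1 near $\zeta$;
- $\psi(x)$, equal to 1 near $x=0$.

We take the supports of $\alpha$ and $\omega$ so thin that only the frequencies retained by $\alpha_1$ and $\alpha_2$ can add up to a point of $\operatorname{supp}\omega$. We take that of $\psi$ so small that $B_i=\alpha_i(hD)\psi$ is microsupported in $\mathcal N$ and $\psi f=\alpha(hD)\psi f+O(h^2)$ in $H_h^2$, and likewise for $g$.

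We have $\psi^2[f,g]=[\psi f,\psi g]$, and Fourier supports add under multiplication. Therefore
$$\omega(hD)\big(\psi^2[f,g]\big)=\omega(hD)\big([B_1f,B_2g]-[B_1g,B_2f]\big)+O(h).$$
By (8), $B_if=E_iF+O(h)$ in $H_h^2$, where $E_i$ is $E$ with the amplitude $a_i=\psi\,\alpha_i(\nabla\phi)\,a$. The functions $E_iF$ and $h\nabla E_iF$ are $O(h^{-1/2})$ in $L^\infty$, and the same holds for $G$. So the remainders contribute $O(h^{1/2})$ to the products, and
$$\omega(hD)\big(\psi^2[f,g]\big)=\omega(hD)\,T(F\otimes G-G\otimes F)+O(h^{1/2}).\tag{9}$$
Here
$$TH(x)=\frac i{2\pi h}\iint e^{i(\phi(x,\tau)+\phi(x,\sigma))/h}\big(\nabla\phi(x,\sigma)-\nabla\phi(x,\tau)\big)a_1(x,\tau)a_2(x,\sigma)H(\tau,\sigma)\,d\tau\,d\sigma.$$

*Step 3: inversion.* At $(x,\tau,\sigma)=(0,\tau_1,\tau_2)$ the mixed Hessian of the phase has the independent columns $\xi'(\tau_1)$ and $\xi'(\tau_2)$. The amplitude there is a nonzero multiple of $\xi^2-\xi^1$. Thus one component of $\omega(hD)T$ is a Fourier integral operator associated with a canonical graph, and it is elliptic at $(\tau_1,\tau_2;0,0)$. It has a bounded microlocal left inverse. So (9) gives
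$$\|(Q_1\otimes Q_2)(F\otimes G-G\otimes F)\|\le C\|[f,g]\|_V+Ch^{1/2}$$
for cutoffs $Q_i$ equal to the identity near $(\tau_i;0)$.

If $A_i$ is microsupported close enough to $(0,\xi^i)$, then $A_iE=A_iEQ_i+O(h^\infty)$. Hence $A_if=A_iEQ_iF+O(h)$, and likewise for $g$. This proves (6). ∎

**Lemma 3.** *For every $w=v-cu$,*
$$\min_{c'}\|v-c'u\|_{V'}\le C\mathcal E,\qquad\text{where}\quad\mathcal E=\|hJ\|_V+h^{1/2}\|w\|_*.$$

*Proof.* Let $\Omega(x,y)=u(x)w(y)-w(x)u(y)$. Call two unit covectors *linked* if $\|(A\otimes A')\Omega\|\le C\mathcal E$ for some $A,A'$ elliptic at them, with $A,A',C$ independent of $j$ and $c$. This relation is symmetric and open. Since $\|u\|_*\le C$, Lemma 2 links any two independent covectors at the same point.

We have the identity
$$u(y)\,\Omega(x,z)=u(x)\,\Omega(y,z)+u(z)\,\Omega(x,y).\tag{10}$$
If $A''$ is elliptic at a point of $\operatorname{supp}\mu$, then $\|A''u\|$ is bounded below. Applying $A\otimes A''\otimes A'$ to (10) shows that two covectors are linked whenever both are linked to the same point of $\operatorname{supp}\mu$.

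Fix $x_0\in V$ and independent $\xi^1,\xi^2\in\operatorname{supp}\mu$ above it. These two are linked. Every unit covector at $x_0$ is independent of one of them, and so is linked to $\xi^1$, directly or through $\xi^2$. Hence all pairs of unit covectors at $x_0$ are linked. Off the unit covectors, ellipticity gives a contribution $O(h^2)\|w\|_*$. A microlocal partition of unity now gives $\|\Omega\|_{D\times D}\le C\mathcal E$ for some disc $D$ about $x_0$.

Cover the closure of $V'$ by finitely many such discs. The norm of $u$ on every open set is bounded below, so (10) carries the estimate along chains of overlapping discs. Thus $\|\Omega\|_{V'\times V'}\le C\mathcal E$. Finally,
$$\|\Omega\|_{V'\times V'}^2=2\|u\|_{V'}^2\min_{c'}\|v-c'u\|_{V'}^2.\qquad∎$$

*Proof of Theorem 1.* Put $e(V)=\min_c\|v-cu\|_V$ and $m(V)=\sup_V|W_j|$. Let $w$ attain the minimum on $V$. Then $\|w\|_*\le C(e(V)+m(V))$.

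Write $hJ=hu\cdot(J/u)$, and use (7) for $u$ and (4) for $J/u$. Lemma 3, applied with a set between $V'$ and $V$, gives
$$e(V')\le Ch^{1/2}\big(e(V)+m(V)\big).\tag{11}$$
From $\operatorname{div}J=-W_juv$ and (4) we also get, for $\eta\in C_c^\infty(V)$,
$$\Big|\int\eta W_juv\Big|\le C_\eta\Big(e(V)+\sqrt{e(V)m(V)}\Big).\tag{12}$$

By Lemma 1 and (11), $e(V)=O(h^{1/2})$ for every $V$. If $V\supset K$, the minimizing constants $c_j$ are therefore bounded above and away from zero in absolute value.

Take a subsequence along which $c_j$ converges and $\tilde\lambda_j-\lambda_j\to\kappa$. Then (12) gives $\int\eta(\kappa+q-\tilde q)\,d\mu=0$ for all $\eta$. The support of $\mu$ projects onto $U$, and the potentials are continuous. This proves a).

Now $W_j=\tilde\lambda_j-\lambda_j-\kappa$ is a constant. For a fixed nonzero $\eta\ge0$, the quantity $|\int\eta uv|$ is bounded below, so (12) gives $|W_j|\le Ce(V)$. Inequality (11) becomes
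$$e(V')\le Ch^{1/2}e(V).$$
Iterating over finitely many nested sets gives $e(V)=O(h^N)$ and $W_j=O(h^N)$ for every $N$. The minimizing constants for different sets $V$ then differ by $O(h^\infty)$, so one sequence $c_j$ serves for all of them. ∎

## The formula

A ray in a polygon can be unfolded. We reflect $R$ repeatedly until the ray becomes a straight segment with a strip around it, extending $q$ evenly and the eigenfunctions oddly. Equation (1) then holds in the strip, and a free wave confined to the strip folds back to a wave with Dirichlet conditions. Egorov's theorem and the propagation of wave packets therefore apply along a ray just as they do in the plane.

*Proof of Theorem 2.* Write $u=u_j$, and put
$$I_A(s)=e^{is/2h}\langle e^{ish\Delta/2}Au,u\rangle.$$
Since $(h\Delta+h^{-1})u=hqu$,
$$I_A'(s)=\frac{ih}2\,e^{is/2h}\langle q\,e^{ish\Delta/2}Au,u\rangle.\tag{13}$$
In particular $I_A(s)=\langle Au,u\rangle+O(h)$ for any bounded $A$.

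Let $p$ be a smooth function, defined on the unfolded strip in case (P). Egorov's theorem gives $p\,e^{ish\Delta/2}A=e^{ish\Delta/2}A_s+O(h)$, where $A_s$ has symbol $a\cdot(p\circ\Phi_s)$ on the unit covectors. Hence, uniformly for $0\le s\le t$,
$$e^{is/2h}\langle p\,e^{ish\Delta/2}Au,u\rangle=I_{A_s}(s)+O(h)\longrightarrow\int a\cdot(p\circ\Phi_s)\,d\mu.$$
By uniform approximation the limit also holds for $p=q$. Integrate (13) and note that $I_A(0)$ is real. This gives (3).

The last assertion holds because $e^{ith\Delta/2}Au$ is $O(h^\infty)$ outside a compact subset of $U$. ∎

**Corollary.** *Let $R=\tilde R$, and let two sequences of normalized eigenfunctions satisfy the hypotheses of Theorem 1 in $U$. Put $W=q-\tilde q+\kappa$. Then $W=0$ in $U$, and*
$$\int_0^tW(\Phi_s\rho)\,ds=0\tag{14}$$
*for every ray from $U$ to $U$ that starts at a point $\rho\in\operatorname{supp}\mu$.*

*Proof.* By (2), $v_j/c_j$ is an eigenfunction with eigenvalue $\lambda_j$ for the potential $\tilde q-\kappa+O(h^\infty)$. It equals $u_j+O(h^\infty)$ on compact subsets of $U$. So the two sequences have the same measure in $U$ and give the same left side in (3). Subtract the right sides and shrink $a$ to $\rho$. ∎

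## The shape of the drum

We recall the translation surface $S$ of a rational polygon [18]. Let $\mathcal D$ be the finite group generated by the linear parts of the reflections in the sides. The surface $S$ is glued from copies $R_d$, $d\in\mathcal D$. A straight line of direction $\theta$ on $S$ projects to a billiard trajectory, which has direction $d\theta$ while the line is in $R_d$. The group $\mathcal D$ acts on $S$ by isometries, with quotient $R$. Let $\Sigma\subset S$ be the set of points above the vertices.

We use two known facts. If no segment of direction $\theta$ joins two points of $\Sigma$, then every half-line of that direction which misses $\Sigma$ is dense [18]. For almost every $\theta$, normalized area is the only invariant probability measure of the flow in direction $\theta$ [14].

**Lemma 4.** *Every set $\mathcal I$ of indices with positive upper density contains a subsequence along which $u_j$ and $v_j$ cross in $U$, and $u_j^2\to1/|R|$ and $v_j^2\to1/|\tilde R|$ weakly in $U$.*

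*In case (P), if $\mathcal I$ has density one and $\Theta$ is an open arc of directions, we can also arrange that $U\times\{\theta\}\subset\operatorname{supp}\mu$ for some $\theta\in\Theta$.*

*Proof.* In case (N) this follows from the quantum ergodicity theorem [24, Chapter 15]: a subsequence of density one has Liouville measure as its semiclassical measure.

In case (P), extend $u_j$ to $S$ by odd reflection and renormalize. Any semiclassical measure $\mu$ on $(S\setminus\Sigma)\times S^1$ has mass at most one, is invariant under $\mathcal D$, and satisfies $\theta\cdot\nabla_x\mu=0$. Treat $v_j$ in the same way on $\tilde S$.

Fix countable dense sets of symbols, and record the matrix elements of $u_j$ and $v_j$ as a point $z_j$ in a compact product of discs. Choose values of $N$ that realize the upper density of $\mathcal I$ and along which
$$\frac1N\sum_{j\le N}\delta_{z_j}\to\mathbb P,\qquad\frac1N\sum_{j\le N,\ j\in\mathcal I}\delta_{z_j}\to\mathbb P'.$$
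Then $0\ne\mathbb P'\le\mathbb P$. Every point of $\operatorname{supp}\mathbb P$ is a pair of semiclassical measures, and every point of $\operatorname{supp}\mathbb P'$ arises from a subsequence of $\mathcal I$.

The local Weyl law [23, Lemma 4] says that the $\mathbb P$-average of $\mu$ is normalized Liouville measure over the interiors of the copies $R_d$. The potential does not affect this law, since it changes a smooth compactly supported function of $-h^2\Delta$ by $O(h^2)$ in norm and $O(1)$ in trace norm. The interiors already account for mass one, so the average is Liouville measure everywhere.

It follows that $\mathbb P$-almost every $\mu$ has mass one and gives no mass to a prescribed null set of directions. Disintegrate $\mu$ over $\theta$. A finite invariant measure gives no mass to the infinite half-lines issuing from $\Sigma$. Unique ergodicity therefore gives $\mu=\text{area}\times\nu$, where $\nu$ is a $\mathcal D$-invariant measure on $S^1$.

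We may require that $\nu$ give no mass to the directions parallel or perpendicular to the reflection axes. Its support then contains two independent directions. The same holds for $v_j$, and we choose such a pair of measures in $\operatorname{supp}\mathbb P'$.

If $\mathcal I$ has density one, then $\mathbb P'=\mathbb P$. The average of $\nu(\Theta)$ is positive, so we can also require $\nu(\Theta)>0$. ∎

**Lemma 5.** *Assume the hypothesis of Theorem 3. Let $\rho$ be a unit covector over $U$ whose trajectories in both drums avoid the vertices between times 0 and $t$. If one of $\Phi_t\rho$ and $\tilde\Phi_t\rho$ lies over $U$, then they are equal.*

*Proof.* Theorem 1 applies to any subsequence supplied by Lemma 4 on which the nodal lines agree. It gives $\tilde\lambda_j/\lambda_j\to1$, so $|R|=|\tilde R|$ by Weyl's law. Consequently $c_j^2\to1$ along every such subsequence.

Fix a real $\chi\in C_c^\infty(U)$, and choose the sign of each $v_j$ to minimize $\|\chi(u_j-v_j)\|$. For every $\varepsilon>0$, the indices with
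$$\|\chi(u_j-v_j)\|+|\tilde\lambda_j-\lambda_j-\kappa|>\varepsilon$$
have density zero. Otherwise Lemma 4 would supply a subsequence contradicting (2).

Now let $h$ be a free parameter. Take $b\in C_c^\infty(0,\infty)$ with $b=1$ near 1, and put $m_h(\lambda)=b(h^2\lambda)e^{-ith\lambda/2}$. Consider the operator
$$M=\chi\,m_h(-\Delta+q)\,\chi=\sum_jm_h(\lambda_j)\,\chi u_j\otimes\chi u_j$$
on $L^2(U)$, and its counterpart $\tilde M$ for the second drum.

The maps from $\ell^2$ to $L^2(U)$ that send the $j$th unit vector to $\chi u_j$, or to $\chi v_j$, are bounded. Only indices $j\le Ch^{-2}$ occur, and $m_h$ has Lipschitz constant $O(h)$. Therefore
$$\|M-\tilde M\|_{HS}^2\le C\sum_{j\le Ch^{-2}}\Big(\|\chi(u_j-v_j)\|^2+|m_h(\lambda_j)-m_h(\tilde\lambda_j)|^2\Big)=o(h^{-2}).$$

Let $\varphi_\rho$, $\rho\in T^*U$, be the normalized Gaussian wave packets in a chart on $U$. Their resolution of the identity gives
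$$\int\|(M-\tilde M)\varphi_\rho\|^2\,d\rho\le Ch^2\|M-\tilde M\|_{HS}^2\to0.$$
So along some sequence of $h$ we have $(M-\tilde M)\varphi_\rho\to0$ for almost every $\rho$.

Deleting the potential changes $M$ by $O(h)$ in norm. Thus, for $\rho$ near the unit covectors and starting a ray, the semiclassical measure of $M\varphi_\rho$ is a point mass at $\Phi_t\rho$. Its weight is nonzero exactly when $\chi$ is nonzero at both ends of the ray. The same holds for $\tilde M$ and $\tilde\Phi_t$. Since $\chi$ is arbitrary, this proves the assertion for almost every $\rho$ near the unit covectors. Continuity gives the rest. ∎

For polygons we need one more piece of notation. Let $\mathcal G$ be the countable group generated by the reflections in the sides of $R$ and $\tilde R$. Let $Z$ be the orbit of all their vertices under $\mathcal G$. Every vertex met in an unfolding lies in $Z$.

Call a direction *generic* if it is not parallel to a reflection axis and no line of that direction contains two points of $Z$. All but countably many directions are generic. In a generic direction every half-line that misses the vertices is dense, in $S$ and in $\tilde S$.

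**Lemma 6.** *The conclusion of Lemma 5 implies that the identity map of $U$ extends to an isometry from $R$ onto $\tilde R$. In case (P), $R=\tilde R$.*

*Proof in case (P).* Fix a generic direction $\theta$. Regard $\Phi_t$ and $\tilde\Phi_t$ as the flows in direction $\theta$ on $S$ and $\tilde S$. Let $U_0$ be the copy of $U$ indexed by the identity, in either surface.

Let $p\in S$ lie above a point outside $Z$. The unfolded line through $p$ contains at most one point of $Z$, so one of its two halves misses $Z$. That half is dense in $S$, and hence $p=\Phi_t\rho$ for some $\rho\in U_0$. The unfolded segment from $\rho$ also misses $Z$, because $Z$ is invariant under $\mathcal G$. Thus $\tilde\Phi_t\rho$ is defined too. The rule
$$H(\Phi_t\rho')=\tilde\Phi_t\rho',\qquad\rho'\in U_0\text{ near }\rho,$$
defines a local isometry near $p$.

By Lemma 5, any two such rules agree on the lines that miss $Z$. These lines are dense, so the rules agree wherever both are defined. Hence $H$ is a local isometry on an open subset of $S$ with countable complement. Paths can avoid a countable set with arbitrarily little added length, so $H$ extends to a 1-Lipschitz map $S\to\tilde S$. Exchanging the drums gives a 1-Lipschitz inverse. Therefore $H$ is an isometry.

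By Lemma 5 again, $H$ maps the copy of $U$ in $R_d$ identically onto the copy in $\tilde R_{\tilde d}$, where $\tilde d\theta=d\theta$. Isometries that agree on an open set agree everywhere. So $H$ intertwines the actions of $\mathcal D$ and $\tilde{\mathcal D}$, and it descends to an intrinsic isometry $R\to\tilde R$ fixing $U$. A local isometry of a connected plane domain is a rigid motion, and this one is the identity.

*Proof in case (N).* Let $X,\tilde X$ be the universal covers and $\Gamma,\tilde\Gamma$ the deck groups. Lift $U$, with its center $x$, to both covers. Put $\Psi=\widetilde{\exp}_x\circ\exp_x^{-1}$. This map preserves distance from $x$, is the identity on $U$, and extends to a homeomorphism of the circles at infinity.

By Lemma 5 there is a bijection $\beta:\Gamma\to\tilde\Gamma$ such that $\Psi=\beta(\gamma)\gamma^{-1}$ on $\gamma U$. Reversing geodesic loops shows that $\beta(\gamma^{-1})=\beta(\gamma)^{-1}$. We shall obtain from $\beta$ an isomorphism that preserves translation lengths.

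We first claim that $\Psi$ takes points $p,p'\in\Gamma x$ at distance at most $r$ to points at distance at most $C(r)$. We may assume that $p$ is far from $x$. Write the metrics in polar coordinates about $x$ as $ds^2+y^2d\theta^2$ and $ds^2+\tilde y^2d\theta^2$. In pinched negative curvature, $y$ and $\tilde y$ grow at least at a fixed exponential rate along rays from $x$. Away from $x$ they also vary by a bounded factor over sets of bounded diameter. The latter follows from the Riccati equation, since two rays with nearby endpoints approach each other exponentially when traced backward.

The angle between $p$ and $p'$ at $x$ is therefore at most $C(r)/y(p)$. Since $\Psi$ is an isometry near $p$, we have $\tilde y(\Psi p)=y(p)$. Move back from $\Psi p$ toward $x$ by a large fixed distance $s_0(r)$. There $\tilde y$ is so small that the circular arc between the two rays has length at most 1. Hence $\tilde d(\Psi p,\Psi p')\le2s_0+1+r$, as claimed.

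Fix $\delta\in\Gamma$, and apply the claim to $\gamma^{-1}x$ and $\gamma^{-1}\delta x$. It shows that $\beta(\gamma)\beta(\delta^{-1}\gamma)^{-1}$ stays in a finite set as $\gamma$ varies. Given a point $z$ at infinity, choose $\gamma_nx\to z$ along which this element has a constant value $\epsilon$. Then
$$\Psi(\gamma_nx)=\epsilon\,\Psi(\delta^{-1}\gamma_nx),\qquad d(\delta x,\gamma_nx)=\tilde d(\epsilon x,\Psi(\gamma_nx)).$$
Let $b_z$ and $\tilde b_{\Psi z}$ be the Busemann functions vanishing at $x$. In the limit,
$$\Psi z=\epsilon\,\Psi(\delta^{-1}z),\qquad b_z(\delta x)=\tilde b_{\Psi z}(\epsilon x).\tag{15}$$

For a given $z$, these conditions determine $\epsilon$. Indeed, a nontrivial deck transformation fixing a point at infinity shifts its Busemann function by a nonzero amount. The sets of $z$ on which (15) holds for the different $\epsilon$ are thus closed and disjoint, and finitely many of them cover the circle. So one $\epsilon$ works for every $z$.

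We have shown that $\delta\mapsto\epsilon=\Psi\delta\Psi^{-1}$, with the maps acting at infinity, is a homomorphism $\Gamma\to\tilde\Gamma$. By symmetry it is an isomorphism. Taking $z$ in (15) to be a fixed point of $\delta$ shows that it preserves translation lengths.

By the marked length spectrum theorem of Otal [21] and Croke [5], such an isomorphism is induced by an isometry $X\to\tilde X$. This isometry agrees with $\Psi$ at attracting fixed points, and hence at all points at infinity. It therefore takes each geodesic through $x$ to its image under $\Psi$. So it fixes $x$ and equals $\Psi$, which is the identity on $U$. ∎

## The potential

*Proof of Theorem 4.* Dyatlov, Jin and Nonnenmacher [6, Theorem 2] prove that, whenever a symbol $a$ is not identically zero on the unit covectors,
$$\|f\|\le C\|\mathrm{Op}_h(a)f\|+Ch^{-1}\log(1/h)\,\|(h^2\Delta+1)f\|$$
for small $h$. For our normalized eigenfunctions the last term tends to zero. So every semiclassical measure of either sequence has full support, and Theorem 1 applies to a subsequence. By the Corollary, $W$ integrates to zero along every geodesic arc from $U$ to $U$.

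Let $\gamma$ be a closed geodesic, and let $\varepsilon>0$. The specification property [4] gives a number $T$ with the following property. For every $n$ there is an arc from $U$ to $U$ which, apart from two end pieces of length at most $T$, stays within $\varepsilon$ of $\gamma$ traversed $n$ times. Integrate $W$ along this arc and divide by $n$. Letting $n\to\infty$ and then $\varepsilon\to0$ gives $\int_\gamma W=0$.

By the theorem of Guillemin and Kazhdan [9], a smooth function on a negatively curved surface whose integrals over all closed geodesics vanish is zero. Hence $W=0$. ∎

*Proof of Theorem 3.* Lemmas 5 and 6 identify $R$ with $\tilde R$. Part b) then follows from Theorem 4.

In case (P), Lemma 4 and the Corollary give (14) for the rays from $U$ to $U$ in a dense set of directions. The constant $\kappa$ is the same for all the subsequences used, since it equals $\tilde q-q$ in $U$. By continuity, (14) holds for every ray from $U$ to $U$.

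Let $W_0$ be $q-\tilde q$ minus its constant value near $\partial R$. Suppose that its compact support $Y$ is not empty. A point outside $Y$ is not an extreme point of the convex hull of $Y$, so it lies on at most two supporting lines of $Y$. Since $Z$ is countable, there is a supporting line $\ell$ of generic direction that meets $Z$ only in $Y$. As $\ell$ contains at most one point of $Z$, we can choose $z\in\ell\cap Y$ so that $\ell\setminus\{z\}$ misses $Z$.

The two trajectories that leave $z$ along $\ell$ avoid the vertices. They are therefore dense, and both enter $U$. Unfold the resulting ray to a segment of $\ell$, and take a thin rectangle around it whose short sides lie in copies of $U$. Let $F$ be the unfolded $W$ in this rectangle and zero outside it. By (14), the integral of $F$ vanishes over every line near $\ell$.

Boman and Quinto [3] show that the analytic wave front set of such a compactly supported function contains no covector conormal to $\ell$. Near $z$, the function $F$ differs from $W_0$ by a constant. Hence the conormal to $\ell$ at $z$ is not in the analytic wave front set of $W_0$.

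But $z\in\operatorname{supp}W_0$, and this support lies on one side of $\ell$. By [12, Theorem 8.5.6], that conormal must belong to the analytic wave front set. This contradiction shows that $W_0=0$. ∎
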